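\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
{\theorembodyfont{\rmfamily} \newtheorem{rem}[thm]{Remark}}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Perf}{\op{Perf}}
\newcommand{\MF}{\op{MF}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Ind}{\op{Ind}}
\newcommand{\RHom}{\op{RHom}}
\newcommand{\REnd}{\op{REnd}}
\newcommand{\opp}{\mathrm{op}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newenvironment{pf}{\par\noindent{\bf Proof.}\ }{\hfill$\Box$\par\medskip}

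\begin{document}
\title{Algebraic non-commutative tori in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The derived category of an abelian variety has formal non-commutative
and gerby deformations, most of which are not algebraic. For every
$n\geq 2$ we construct a $2n$-dimensional family of smooth and proper
Calabi--Yau categories which deforms the derived category of an abelian
$n$-fold. Its very general member $\cC$ is neither the twisted derived
category of a variety nor a product of examples of smaller dimension.
The category $\cC\otimes\cC^{\opp}$ is Fourier--Mukai equivalent to a
simple abelian variety of dimension $2n$.
\end{abstract}

\tableofcontents

\section{Introduction}

The derived category of a complex abelian variety $X$ has more
deformations than $X$ does. To first order they are classified by
\begin{equation}\label{eq:hh2}
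HH^{2}(X)=H^{0}(X,\wedge^{2}T_{X})\oplus H^{1}(X,T_{X})\oplus
H^{2}(X,\cO_{X}).
\end{equation}
The outer summands give non-commutative tori and gerbes. Ben-Bassat,
Block and Pantev \cite{BBP} constructed these deformations to all orders
and proved that Mukai's duality \cite{Mukai} exchanges them. They worked
over a formal disk, because a quantized torus is not algebraic in the
sense of \cite{Kontsevich}. Indeed, as they point out, no ample line
bundle can be quantized.

There is a notion of algebraicity which makes no reference to line
bundles and is invariant under all Fourier--Mukai transforms: one asks
that the dg category be smooth and proper. For the derived category of a
compact complex manifold this is equivalent to the algebraicity of the
manifold \cite{TV2}. So it is natural to ask which non-commutative tori
are smooth and proper, and whether any of them are really new. The
evident examples are the categories of sheaves on abelian varieties
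twisted by Brauer classes. Other examples are known in dimension two, and
one can take tensor products.

We show that new examples exist in every dimension. Let $E$ be the Fermat
cubic curve and let $n\geq2$. We deform the derived category of $X=E^{n}$
to a family of smooth and proper categories $\cC_{s}$ over an algebraic
variety of dimension $2n$. Mukai's duality survives in the form of an
equivalence
\[
\cC_{s}\otimes\cC_{s}^{\opp}\cong\Perf(A_{s}),
\]
where $A_{s}$ is an abelian variety deforming $X\times X^{\vee}$. For very
general $s$ the variety $A_{s}$ is simple. This prevents $\cC_{s}$ from
being a twisted derived category, or a product of non-commutative tori of
smaller dimension. It also shows that in every even dimension $\geq 4$
there are simple abelian varieties whose derived categories are
non-trivial tensor products. The precise statement is
Theorem~\ref{thm:main}.

The main difficulty is to find a non-zero object which survives the
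deformation. In the directions we need, neither points nor line bundles
do, and in high dimension the obstruction space of a more complicated
object is large. We deform a whole diagram of objects instead. Using
matrix factorizations we construct a functor $F$ to $\Perf(X)$,
equivariant under a finite group, all of whose invariant natural
transformations come from $HH^{*}(X)$. This forces $F$ to deform to all
orders in each direction in which it deforms to first order. We then
prove an algebraization criterion, valid for any abelian variety, which
shows that the resulting formal category is smooth and proper. The general
facts on deformations that we use are collected in two appendices.

We do not determine all algebraic non-commutative tori. Our family lies
in the $n^{2}$-dimensional space of deformations that preserve a certain
autoequivalence of $\Perf(X)$, and it fills this space only for $n=2$.
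See Remark~\ref{rem:scope}.

\subsection*{Relation to other works}

Toda \cite{Toda} deformed Fourier--Mukai transforms to first order, and
Arinkin, Block and Pantev \cite{ABP} extended the formal theory of
\cite{BBP} beyond tori. Analytic versions of the categories and of the
duality were constructed by Block \cite{Block}, and recently for all
generalized complex tori in \cite{AB,ACHRW}. These works concern the
construction of the categories and of equivalences between them. Our
question is when they are algebraic.

Polishchuk \cite{Polishchuk} viewed $\Perf(X)$ as a Schr\"odinger
representation of the symplectic abelian variety $X\times X^{\vee}$. He
attached such a category to every symplectic abelian variety which has a
Lagrangian abelian subvariety, and the result is a twisted abelian
variety. Our $\cC_{s}$ plays the same role for $A_{s}$, which has no
proper non-zero abelian subvariety at all.

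The closest results are in dimensions two and three. Bayer, Perry,
Pertusi and Zhao construct non-commutative abelian surfaces; see
\cite[Example~3.20]{Pertusi} for an account. Markman \cite{Markman}
introduced secant sheaves on an abelian variety $X$. He observed that
Orlov's equivalence between $X\times X$ and $X\times X^{\vee}$ turns
suitable non-commutative deformations of the former into abelian
varieties of Weil type, and we take this idea from him. He carried out
the deformation for abelian threefolds by means of semiregularity, a
method extended by Perry \cite{Perry}. In dimension four or more we know
of no earlier example with the properties in Theorem~\ref{thm:main}(c).

The rank one factorizations from which we build $F$ are the permutation
branes of the physics literature \cite{BG,ERR}. The description of
Hochschild cohomology by twisted sectors is taken from \cite{BFK2,PV}.

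\subsection*{Notation and terminology}

We work over $\bC$. Tensor products are derived, and dg categories are
taken up to Morita equivalence unless a model is specified.

\begin{description}
\item[$A_{0}$] the abelian variety $X\times X^{\vee}$.
\item[$B^{e}$, $\Delta$] the algebra $B\otimes B^{\opp}$ and the diagonal
  bimodule.
\item[$C^{*}(\cA)$] the normalized Hochschild cochain complex of a dg
  category.
\item[$E$] the curve $x^{3}+y^{3}+z^{3}=0$, with origin $(1:-1:0)$.
\item[$\iota$] the inversion of an abelian variety.
\item[$\cO_{0}$] the skyscraper sheaf at the origin, or the structure sheaf
  of the zero section.
\item[$\cP(B)$] the category of $B$-modules which are perfect over $R$.
\item[$R$, $\fm$] a formal power series ring over $\bC$ in finitely many
  variables, and its maximal ideal. For an algebra or a module $M$ over $R$
  we put $M_{0}=M\otimes_{R}\bC$.
\item[$\langle T\rangle$] the thick subcategory generated by $T$.
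\item[$\zeta$] a primitive cube root of unity.
\end{description}

\section{The classical situation}

\subsection{Kernels on an abelian variety}

Let $X$ be an abelian variety of dimension $n$. The algebra $HH^{*}(X)$ is
the exterior algebra on $HH^{1}(X)=H^{0}(T_{X})\oplus H^{1}(\cO_{X})$.
Bimodules over $\Perf(X)$ are kernels on $X\times X$. Pull a kernel $K$
back by $(a,x)\mapsto(x,x+a)$, apply Mukai's transform in the variable
$x$, and shift by $[n]$. This gives Orlov's equivalence \cite{Orlov1}
\[
\Phi:\Perf(X\times X)\longrightarrow\Perf(A_{0}).
\]
The derived fiber of $\Phi(K)$ at $(a,\alpha)$ is
\begin{equation}\label{eq:fiber}
R\Gamma\bigl(X,\,K|_{\{(x,x+a)\}}\otimes\alpha\bigr)[n].
\end{equation}
The functor $\Phi$ takes $\Delta$ to $\cO_{0}$. The skyscraper sheaves on
$A_{0}$ correspond to the compositions of translations with tensor
products by elements of $\op{Pic}^{0}(X)$. These form the identity
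component of the group of autoequivalences of $\Perf(X)$.

\begin{defn}\label{defn:nc}
A {\em non-commutative abelian variety} of dimension $n$ is a smooth and
proper dg category $\cC$ with Serre functor $[n]$, for which there are an
abelian variety $A$ of dimension $2n$ and an equivalence
$\cC\otimes\cC^{\opp}\cong\Perf(A)$ taking $\Delta$ to $\cO_{0}$.
\end{defn}

Suppose that $\Perf(B_{0})\cong\Perf(X)$. A deformation $B$ of the dg
algebra $B_{0}$ gives a deformation $B^{e}$ of $\Perf(X\times X)$, and hence
one of $\Perf(A_{0})$. To first order it is computed as follows (compare
\cite{Markman}).

\begin{lem}\label{lem:tangent}
Fix an equivalence $\Perf(X\times X)\cong\Perf(A_{0})$ taking $\Delta$ to
$\cO_{0}$. There are isomorphisms $\partial:HH^{1}(X)\to H^{0}(T_{A_{0}})$
and $\epsilon:HH^{1}(X)\to H^{1}(\cO_{A_{0}})$ with the following
property. If a first order deformation $B$ has class $hk$, with
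$h,k\in HH^{1}(X)$, then the component in $H^{1}(T_{A_{0}})$ of the class of
$B^{e}$ is
\[
\partial(h)\otimes\epsilon(k)-\partial(k)\otimes\epsilon(h).
\]
\end{lem}
\begin{pf}
The two factors of $X\times X$ give algebra homomorphisms
$h\mapsto h^{L}$ and $h\mapsto h^{R}$ from $HH^{*}(X)$ to $HH^{*}(A_{0})$.
Both $h^{L}$ and $h^{R}$ act on $\Delta$ by $h$. The action of
$HH^{1}(A_{0})$ on $\cO_{0}$ is the projection to $H^{0}(T_{A_{0}})$. So if
$\partial(h)$ is the projection of $h^{L}$ and $\epsilon(h)=h^{L}-h^{R}$,
then $\partial$ and $\epsilon$ are isomorphisms onto the stated spaces.

The class of $B^{e}$ has the form $(hk)^{L}+\xi^{R}$. It acts by zero on
$\Delta$, because $\Delta$ lifts. Hence $\xi=-hk$, and the class is
\[
h^{L}k^{L}-h^{R}k^{R}=h^{L}\epsilon(k)+\epsilon(h)k^{L}-\epsilon(h)\epsilon(k).
\]
The formula follows.
\end{pf}

\subsection{The Fermat curve}

Consider the autoequivalence
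\[
\rho(M)=\op{Cone}\bigl(R\Gamma(M(1))\otimes\cO_{E}\to M(1)\bigr)
\]
of $\Perf(E)$. It satisfies $\rho^{3}\cong[2]$; see (M1) below. On
$X=E^{n}$ we also write $\rho$ for the product of $n$ copies of this
functor. We denote a functor and its kernel by the same symbol.

\begin{lem}\label{lem:ample}
For $X=E^{n}$ the objects $\Phi(\iota\rho)$ and $\Phi(\iota\rho^{-1})$ are
shifts of line bundles on $A_{0}$, whose ratio is ample or anti-ample.
\end{lem}
\begin{pf}
Everything is an external power, so we may assume $n=1$. The kernel of
$\rho$ is $N[1]$, where $N=p_{1}^{*}\cO(1)\otimes\cO(-\Delta)$. The kernel of
$\rho^{-1}$ is the transpose of $N^{-1}$. The line bundle $N$ has degree $3$
on the diagonal, and degree $3-4=-1$ on the translates of the
antidiagonal. By \eqref{eq:fiber} we get $\Phi(\iota\rho)=L'[1]$ and
$\Phi(\iota\rho^{-1})=L''[1]$ for line bundles $L'$ and $L''$. Moreover
\[
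\chi(L',L'')=\chi(\Delta,\rho^{-2})=\chi(\Delta,\rho)=-\chi(\cO_{\Delta},N)=3.
\]
A line bundle with positive Euler characteristic on an abelian surface is
ample or anti-ample.
\end{pf}

\section{A functor with few natural transformations}

In this section $X=E^{n}$ with $n\geq2$.

\subsection{Matrix factorizations}

Let $W$ be a sum of cubes of independent variables. Let $G$ be a group of
diagonal matrices which contains the scalars $\Gm$ and multiplies $W$ by a
character. We write $\MF(W,G)$ for the dg category of $G$-equivariant
matrix factorizations $(N,Q)$, $Q^{2}=W$. The shift $[2]$ is the twist by
that character. We use three known facts.
\begin{itemize}
\item[(M1)] There is an equivalence $\MF(x^{3}+y^{3}+z^{3},\Gm)\cong\Perf(E)$
  \cite{Orlov2}, under which the grading shift $(1)$ corresponds to $\rho$
  \cite[Proposition~5.8]{BFK1}.
\item[(M2)] We have $\MF(W,G)^{\opp}\cong\MF(-W,G)$, and the external
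  product gives an equivalence
  \[
  \MF(W,G)\otimes\MF(W',G')\cong\MF(W+W',G\times_{\Gm}G').
  \]
  The diagonal bimodule corresponds to the structure sheaf of the diagonal,
  induced from $G$ to $G\times_{\Gm}G$ \cite{BFK2,PV}.
\item[(M3)] The twists of the residue field by the characters of $G$
  generate $\MF(W,G)$ \cite{BFK2,PV}.
\end{itemize}
Induction from $\Gm$ to $G$ is adjoint to restriction on both sides, and so
\begin{equation}\label{eq:mackey}
\Ext^{*}(\Ind N,\Ind N)=\bigoplus_{g\in G/\Gm}\Ext^{*}(N,g^{*}N).
\end{equation}

For $\Gm$-equivariant $N$ and $N'$ let $\sH(N,N')$ be the cohomology of the
$\mathbb{Z}/2$-graded complex of all morphisms. We give the elements of
$\Ext^{k}(N,N'(j))$ the {\em charge} $k+2j/3$. This is a grading of
$\sH(N,N')$ by $\frac13\mathbb{Z}$, and the piece of integer charge $k$ is
$\Ext^{k}(N,N')$. The functor $\sH$ takes external products to tensor
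products.

For a linear form $\ell$ dividing $W$, let $[\ell]$ be the rank one
factorization $(\ell,W/\ell)$. We need two cases, which are checked directly
on $2\times2$ matrices.
\begin{itemize}
\item[(R1)] If $W=u^{3}$, then $\sH([u],[u])$ has a basis $1,\eta$ of charges
  $0,1/3$.
\item[(R2)] If $W=u^{3}+v^{3}=\ell\ell'\ell''$, then
  $\sH([\ell],[\ell])=\bC[u,v]/(\ell,\ell'\ell'')$ has a basis $1,u$ of
  charges $0,2/3$. The space $\sH([\ell],[\ell'])$ is spanned by
  \[
  \eta=\begin{pmatrix}0&1\\-\ell''&0\end{pmatrix},
  \]
  of charge $1/3$. The composition $[\ell]\to[\ell']\to[\ell]$ of two such
  classes is $-\ell''$, which is non-zero.
\end{itemize}
In both cases a closed morphism of charge $1/3$ is non-zero in cohomology
as soon as its constant entry is non-zero. Also, if we multiply all the
variables by $\lambda\in\mu_{3}$, then a class of charge $c/3$ is multiplied
by $\lambda^{-c}$.

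\subsection{A basis of Hochschild classes}

Let $u$ be one of the variables, let $g_{u}$ multiply $u$ by $\zeta$ and fix
the other variables, and let $e=\pm1$. The factorizations $N$ and
$N'=g_{u}^{e*}N$ agree modulo $u$. So there is a short exact sequence of dg
functors
\[
0\to uN'\to N\times_{N/uN}N'\to N\to0 .
\]
Its extension class is a natural transformation $s^{e}_{u}$ in the derived
sense. Up to sign its value on $(N,Q)$ is the odd morphism
\begin{equation}\label{eq:s}
(g_{u}^{e*}Q-Q)/u:N\longrightarrow g_{u}^{e*}N,
\end{equation}
of charge $1/3$. On an external product, $s_{u}^{e}$ acts through the factor
which contains $u$. On the factorizations in (R1) and (R2) it is a non-zero
multiple of $\eta$.

For the Fermat curve the element $g_{x}g_{y}g_{z}$ lies in $\Gm$, so its
pullback is canonically isomorphic to the identity functor. Hence
\[
\sigma^{e}=s^{e}_{x}s^{e}_{y}s^{e}_{z}\in HH^{1}(E).
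\]
When $N$ is replaced by $N(1)$, the canonical isomorphism changes by a
primitive cube root of unity. Thus conjugation by $\rho$ multiplies
$\sigma^{+}$ and $\sigma^{-}$ by the two primitive cube roots of unity. Both
classes act non-trivially on $[x]\boxtimes[y]\boxtimes[z]$. Therefore they
form a basis of $HH^{1}(E)$.

By (M1) and (M2) we have $\Perf(X)=\MF(W,G)$, where
\[
W=\sum_{i=1}^{n}(x_{i}^{3}+y_{i}^{3}+z_{i}^{3}),\qquad
G=\{(t_{1},\dots,t_{n}):t_{1}^{3}=\dots=t_{n}^{3}\},
\]
and $t_{i}$ scales $x_{i},y_{i},z_{i}$. The algebra $HH^{*}(X)$ is the
exterior algebra on the $2n$ classes $\sigma_{p}=\sigma^{e}_{i}$, which we
index by the symbols $p=i^{e}$.

Let $\Gamma$ be the graph on these $2n$ symbols with the edges
\[
\{1^{+},1^{-}\},\qquad\{i^{+},(i+1)^{-}\},\quad\{i^{-},(i+1)^{+}\}
\quad(1\leq i<n),\qquad\{n^{+},n^{-}\}.
\]
It is a single cycle of length $2n$, along which the signs alternate. In
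particular $\sigma_{p}\sigma_{q}$ is fixed by $\rho$ for each edge $\{p,q\}$.

\subsection{The functor}

Put $\cS=\MF(z_{1}^{3}+\dots+z_{n}^{3},\Gm)$ and
\[
P=[x_{1}]\boxtimes[y_{1}+x_{2}]\boxtimes\dots\boxtimes
[y_{n-1}+x_{n}]\boxtimes[y_{n}].
\]
We number the factors of $P$ from $0$ to $n$. Define
\[
F:\cS\to\MF(W,G),\qquad F(M)=\Ind(P\boxtimes M).
\]
The functor $\rho$ is the twist by the character $t_{1}\cdots t_{n}$, so the
projection formula gives
\begin{equation}\label{eq:rhoF}
\rho F(M)=F(M(n)).
\end{equation}

\begin{lem}\label{lem:generate}
Let $k\in\cS$ be the residue field. The objects $F(k),F(k(1)),F(k(2))$
generate $\Perf(X)$. The object $F(k)$ is non-zero and has no
self-extensions of negative degree.
\end{lem}
\begin{pf}
The factorization $P\boxtimes k$ corresponds to the structure sheaf of a
linear subspace. A Koszul complex expresses the residue field in terms of
its twists. Every twist of the residue field by a character of $G$ is a
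summand of an induced one, so the first claim follows from (M3). The second
follows from \eqref{eq:mackey}, since all charges in (R1) and (R2) are
non-negative and the identity is non-zero.
\end{pf}

Let $H=\mu_{3}^{n+1}$, and let $(\lambda_{0},\dots,\lambda_{n})\in H$ act by
\[
x_{i}\mapsto\lambda_{i-1}x_{i},\qquad y_{i}\mapsto\lambda_{i}y_{i},\qquad
z_{i}\mapsto(\lambda_{i-1}\lambda_{i})^{-1}z_{i}.
\]
The variables in the factor number $j$ of $P$ are multiplied by
$\lambda_{j}$. So $P$ is naturally $H$-equivariant, and $F$ commutes with $H$.
Since $x_{i}y_{i}z_{i}$ is invariant, \eqref{eq:s} shows that $H$ acts
trivially on $HH^{*}(X)$.

Write $\op{Nat}^{*}(F)$ for the algebra of derived natural transformations
from $F$ to itself. The following computation is the heart of the paper.

\begin{prop}\label{prop:nat}
The homomorphism $HH^{*}(X)\to\op{Nat}^{*}(F)^{H}$ is surjective. Its kernel
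is the ideal generated by the classes $\sigma_{p}\sigma_{q}$, where $\{p,q\}$
is an edge of $\Gamma$.
\end{prop}
\begin{pf}
By (M2), $\cS^{\opp}\otimes\Perf(X)=\MF(W+\sum w_{i}^{3},\widetilde{G})$. Here
$\widetilde{G}=\Gm\times_{\Gm}G$, the first factor scales all the $w_{i}$, and
$H$ acts on $w_{i}$ as it does on $z_{i}$. The kernel of $F$ is $K=\Ind N$,
where
\[
N=P\boxtimes[z_{1}+w_{1}]\boxtimes\dots\boxtimes[z_{n}+w_{n}].
\]
We have $\op{Nat}^{*}(F)=\Ext^{*}(K,K)$, and the homomorphism in question is
the action of $HH^{*}(X)$ on $K$.

\medskip\noindent
{\bf Step 1.} We find a basis of $\Ext^{*}(K,K)$. The cosets in
$\widetilde{G}/\Gm$ are represented by the elements $g$ which fix all the
$w_{i}$ and multiply $x_{i},y_{i},z_{i}$ by $\zeta^{\gamma_{i}}$, with
$\gamma\in(\mathbb{Z}/3)^{n}$. A basis of $\sH(N,g^{*}N)$ is obtained by
choosing a charge $c_{j}/3$ for the factor number $j$ of $P$, and a charge
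$f_{i}/3$ for the factor $[z_{i}+w_{i}]$. By (R1) and (R2) the numbers
$c_{j},f_{i}\in\{0,1,2\}$ are subject exactly to the conditions
\begin{gather}
f_{i}=1\iff\gamma_{i}\neq0\qquad(1\leq i\leq n),\label{eq:c1}\\
c_{j}=1\iff\gamma_{j}\neq\gamma_{j+1}\qquad(0<j<n),\label{eq:c2}\\
c_{0}\neq2,\qquad c_{n}\neq2.\label{eq:c3}
\end{gather}
By \eqref{eq:mackey}, the triples $(\gamma,c,f)$ of integer total charge give
a basis of $\Ext^{*}(K,K)$. In particular $\Ext^{0}(K,K)=\bC$. So the action
of $H$ on $\Ext^{*}(K,K)$ does not depend on the choice of an equivariant
structure on $K$, and we may compute it factor by factor.

\medskip\noindent
{\bf Step 2.} We find the invariants. Every basis vector is an eigenvector
of $H$. It is invariant if and only if
\begin{equation}\label{eq:c4}
c_{j}\equiv f_{j}+f_{j+1}\pmod 3\qquad(0\leq j\leq n),
\end{equation}
where $f_{0}=f_{n+1}=0$. The total charge is then an integer, and $c$ is
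determined by $f$. By \eqref{eq:c1} the pair $(f_{i},\gamma_{i})$ is one of
\[
(0,0),\qquad(1,1),\qquad(1,-1),\qquad(2,0).
\]
We record these four cases by the sets $I_{i}=\varnothing$, $\{i^{+}\}$,
$\{i^{-}\}$, $\{i^{+},i^{-}\}$ respectively.

Condition \eqref{eq:c3} says that $I_{1}$ and $I_{n}$ have at most one element.
Condition \eqref{eq:c2} holds automatically if $I_{j}$ or $I_{j+1}$ is empty.
Suppose that neither is empty. If $f_{j}=f_{j+1}=1$, then $c_{j}=2$, and
\eqref{eq:c2} says that the two signs agree. If $\{f_{j},f_{j+1}\}=\{1,2\}$,
then $c_{j}=0$ and $\gamma_{j}\neq\gamma_{j+1}$, which is forbidden. If
$f_{j}=f_{j+1}=2$, then $c_{j}=1$ and $\gamma_{j}=\gamma_{j+1}$, which is also
forbidden. Hence the invariant basis vectors correspond to the sets
$I=\bigcup I_{i}$ which contain no edge of $\Gamma$.

\medskip\noindent
{\bf Step 3.} We compute the action of a monomial
$\sigma_{I}=\prod_{p\in I}\sigma_{p}$. It lies in the summand of
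\eqref{eq:mackey} with $\gamma_{i}=\sum_{i^{e}\in I}e$. Up to a non-zero scalar
it is a tensor product over the rank one factors of $N$. On a given factor
we compose the morphisms $s^{e}_{u}$, for $i^{e}\in I$ and for those
$u\in\{x_{i},y_{i},z_{i}\}$ which occur in the factor.

Suppose that $I$ contains no edge. Then every factor receives at most two of
these morphisms. If it receives two, then it is of type (R2), and the
composition is $s^{+}_{u}s^{-}_{u}$ or $s^{e}_{y_{j}}s^{e}_{x_{j+1}}$. In both
cases it has the form $[\ell]\to[\ell']\to[\ell]$, and so is non-zero. Thus
$\sigma_{I}$ maps to a non-zero multiple of the basis vector labeled by $I$.

Suppose that $I$ is an edge. Then one of the factors of $P$ receives a class
of charge $2/3$ which lies either in $\sH([u],[u])$ or in
$\sH([\ell],[\ell'])$. Such a class is zero. This proves the proposition.
\end{pf}

\section{The formal deformation}

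Let $X=E^{n}$, and let $R$ be the power series ring with one variable
$t_{pq}$ for each edge of $\Gamma$. We order each edge so that $p$ has the
sign $+$.

\begin{prop}\label{prop:formal}
There is a dg $R$-algebra $B$, perfect over $R$, with
$\Perf(B_{0})\cong\Perf(X)$ and with the following properties.
\begin{itemize}
\item[{\bf(a)}] The class of $B$ modulo $\fm^{2}$ is
  $\sum t_{pq}\sigma_{p}\sigma_{q}$.
\item[{\bf(b)}] As a complex of $R$-modules, $B$ has $R$ as a direct summand.
\item[{\bf(c)}] The bimodules $\rho$, $\rho^{-1}$ and $\iota$ lift to
  $\cP(B^{e})$.
\end{itemize}
\end{prop}
\begin{pf}
Let $\cD$ be the dg category with the same objects as $\cS$ and with
$\cD(M,M')=\op{Hom}(FM,FM')$. By Lemma~\ref{lem:generate} it is a model of
$\Perf(X)$. The functor $F$ is injective on morphism complexes, so $\cS$ is a
(non-full) dg subcategory of $\cD$. If we regard factorizations as matrices,
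then $H$ acts strictly on the pair $(\cD,\cS)$. By \eqref{eq:rhoF} so does
$\rho$, and the two actions commute.

The automorphism $\rho^{3}$ is the shift $[2n]$. To make it act trivially we
use only those Hochschild cochains which are unchanged when any one object
is shifted by $[2]$. This does not affect cohomology, because these are just
the cochains of a full subcategory with one object in each orbit of $[2]$.
The finite group $\Sigma=H\times\mathbb{Z}/3$ now acts on the exact sequence
\[
0\to J\to C^{*}(\cD)\to C^{*}(\cS,\cD)\to0 .
\]
Here $J$ consists of the cochains which vanish whenever all their arguments
lie in $\cS$. In particular their components with no arguments vanish. If one
such cochain is substituted into another, the result again lies in $J$.
Therefore $J[1]$ is a dg Lie subalgebra of $C^{*}(\cD)[1]$.

The complex $C^{*}(\cS,\cD)$ computes $\op{Nat}^{*}(F)$. Take
$\Sigma$-invariants. By Proposition~\ref{prop:nat} the long exact sequence
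breaks into short exact sequences
\[
0\to H^{k}(J^{\Sigma})\to HH^{k}(X)^{\Sigma}\to\op{Nat}^{k}(F)^{\Sigma}\to0 .
\]
So $H^{2}(J^{\Sigma})$ has the basis $\sigma_{p}\sigma_{q}$ indexed by the
edges, and $H^{3}(J^{\Sigma})$ injects into $HH^{3}(X)$. The dg Lie algebra
$C^{*}(\cD)[1]$ is unobstructed by Lemma~\ref{lem:inversion}. By
Lemma~\ref{lem:dgla}(a), $J^{\Sigma}[1]$ is unobstructed too. Hence it has a
Maurer--Cartan element over $R$ whose linear term has class
$\sum t_{pq}\sigma_{p}\sigma_{q}$.

This element has no curvature, so it defines an $A_{\infty}$-category
$\cD_{R}$ over $R$ which deforms $\cD$. The morphism complexes of $\cD_{R}$ are
complete and their reductions have finite dimensional cohomology, so they
are perfect over $R$. Let $B$ be a dg model for the endomorphism algebra of
$U=k\oplus k(1)\oplus k(2)$ in $\cD_{R}$. Then (a) holds.

The endomorphism complex of $k$ is a summand of $B$. By
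Lemma~\ref{lem:generate} its minimal free model over $R$ lies in degrees
$\geq0$. The identity is a cocycle which is non-zero modulo $\fm$, so it spans
a direct summand. This is (b).

Finally, $\rho$ is an automorphism of $\cD_{R}$, so the bimodules
$\cD_{R}(U,\rho^{\pm1}U)$ lift $\rho^{\pm1}$. The bimodule $\iota$ lifts by
Lemma~\ref{lem:inversion}.
\end{pf}

\section{An algebraization criterion}

A formal deformation of a smooth and proper algebra need not be smooth. For
instance $\REnd_{R}(R/t)$, with $R=\bC[[t]]$, deforms an algebra Morita
equivalent to $\bC$, and its generic fiber is zero. The next theorem takes
the place of Grothendieck's existence theorem. The ample line bundle in it
lives on $X\times X^{\vee}$, and no line bundle on $X$ is required to lift.

\begin{thm}\label{thm:criterion}
Let $X$ be any abelian variety of dimension $n$. Let $B$ be a dg $R$-algebra,
perfect over $R$, with $\Perf(B_{0})\cong\Perf(X)$. Assume that
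\begin{itemize}
\item[{\bf(i)}] the complex $B$ has $R$ as a direct summand;
\item[{\bf(ii)}] there are two line bundles on $A_{0}$ with ample ratio, whose
  images under $\Phi^{-1}$ lift to $\cP(B^{e})$.
\end{itemize}
Then $\cC=\cP(B)$ is smooth and proper over $R$, with closed fiber
$\Perf(X)$. There are a projective abelian scheme $A$ over $R$ with closed
fiber $A_{0}$, and equivalences
\[
\cC\otimes_{R}\cC^{\opp}\cong\cP(B^{e})\cong\Perf(A),
\]
which take the diagonal bimodule of $\cC$ to $\Delta$ and to $\cO_{0}$.
\end{thm}
\begin{pf}
After composing $\Phi$ with the tensor product by a line bundle, we may
assume that the three objects $\cO_{0}$, $\cO$ and $L$ of $\Perf(A_{0})$ lift
to $\cP(B^{e})$, where $L$ is ample. The lift of $\cO_{0}$ is $\Delta=B$.

\medskip\noindent
{\bf Step 1.} We show that $B^{e}$ is a commutative deformation of $A_{0}$.
Let $\cA$ be the full dg subcategory of $\Perf(A_{0})$ on
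$\cO_{0},\cO,L,\dots,L^{m}$, where $m=3(2n+1)$. Let $J'\subset C^{*}(\cA)$
consist of the cochains whose components with no arguments vanish at
$\cO_{0}$, $\cO$ and $L$. Then $J'[1]$ is a dg Lie subalgebra. By (D1)--(D3) of
Appendix~\ref{app:def}, the deformation $B^{e}$ is represented by a
Maurer--Cartan element $\nu$ of $J'[1]$. There is an exact sequence
\begin{equation}\label{eq:les}
\bigoplus_{M}\Ext^{1}(M,M)\to H^{2}(J')\to HH^{2}(A_{0})\to
\bigoplus_{M}\Ext^{2}(M,M),
\end{equation}
where $M$ runs over the three objects. Decompose $HH^{2}(A_{0})$ as in
\eqref{eq:hh2}. Its action on $\cO_{0}$ is the projection to the first
summand, and its action on $\cO$ is the projection to the last. A class in
$H^{1}(T_{A_{0}})$ acts on $L$ by contraction with $c_{1}(L)$, up to sign. So
the kernel of the last map in \eqref{eq:les} consists of the Kodaira--Spencer
classes of the deformations of $A_{0}$ to which $L$ lifts.

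Now consider the problem of deforming the scheme $A_{0}$ together with a
section and the two line bundles $\cO$ and $L$. This problem is unobstructed,
since in characteristic zero polarized abelian varieties are unobstructed
\cite{Oort} and the dual abelian scheme is smooth. A solution determines
lifts of all objects of $\cA$, and hence a Maurer--Cartan element of $J'[1]$.
By \eqref{eq:les} the first order solutions map onto $H^{2}(J')$.

We construct, order by order, a solution and a gauge equivalence of its
Maurer--Cartan element with $\nu$. Given these modulo $\fm^{j}$, extend both
arbitrarily modulo $\fm^{j+1}$. The two Maurer--Cartan elements then differ by
a cocycle. By the surjectivity just noted we can change the extension of the
solution so that this cocycle is a coboundary. We absorb the coboundary into
the gauge equivalence.

Since $L$ is ample, the resulting formal scheme is the completion of a
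projective abelian scheme $A$ over $R$. Let $\mathcal{L}$ be the lift of $L$.
The bundle $\mathcal{L}^{3}$ is relatively very ample, so
$\mathcal{L}\oplus\dots\oplus\mathcal{L}^{m}$ generates $\Perf(A)$. By (D2) and
(D3) it corresponds to an object $T\in\cP(B^{e})$ with the same endomorphism
algebra. This algebra is smooth over $R$. Lemma~\ref{lem:gen} now gives
\[
\cP(B^{e})=\langle T\rangle\cong\Perf(A).
\]
The image of $\Delta$ is a lift of $\cO_{0}$, so it is the structure sheaf of a
section. We take this section as the origin of $A$.

\medskip\noindent
{\bf Step 2.} We resolve the diagonal by external products. By
Lemma~\ref{lem:nak} the endomorphism algebra of the
$B^{e}\otimes_{R}B^{e}$-module $T\otimes_{R}T$ is the tensor square of that of
$T$. It is again smooth, so Lemma~\ref{lem:gen} gives
\[
\cP(B^{e}\otimes_{R}B^{e})=\langle T\otimes_{R}T\rangle .
\]
An object of this category carries two left actions $l_{1},l_{2}$ and two
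right actions $r_{1},r_{2}$ of $B$. On $T\otimes_{R}T$ the pair $(l_{i},r_{i})$
acts on the $i$-th factor. Let $Z=B\otimes_{R}B$, where $(l_{1},r_{2})$ acts on
the first factor and $(l_{2},r_{1})$ acts on the second. Then
$Z\in\langle T\otimes_{R}T\rangle$.

Now forget the actions $r_{1}$ and $l_{2}$. The object $T\otimes_{R}T$ becomes
the bimodule $T_{l}\otimes_{R}T_{r}$, where $T_{l}$ and $T_{r}$ denote $T$ viewed
as a left and as a right module. The object $Z$ becomes the tensor product of
the bimodule $\Delta$ with the complex $B$. By (i) it contains $\Delta$ as a
summand. Therefore
\begin{equation}\label{eq:diag}
\Delta\in\langle T_{l}\otimes_{R}T_{r}\rangle .
\end{equation}

\medskip\noindent
{\bf Step 3.} Let $T_{r}^{*}=\RHom_{R}(T_{r},R)$, which is a left $B$-module.
For $M\in\cP(B)$ we have $M=\RHom_{B}(\Delta,M)$, so \eqref{eq:diag} gives
\begin{equation}\label{eq:M}
M\in\bigl\langle\,T_{r}^{*}\otimes_{R}\RHom_{B}(T_{l},M)\,\bigr\rangle .
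\end{equation}
By Lemma~\ref{lem:nak} it follows that $T_{r}^{*}$ generates $\cC$ and that
$\cC$ is proper. The closed fiber of $\cC$ embeds in $\Perf(B_{0})$ and contains
$B_{0}$, so it is $\Perf(X)$.

Put $M^{\vee}=\RHom_{B}(M,B)$. Reducing modulo $\fm$ and using
Lemma~\ref{lem:nak}, we see that $M\mapsto M^{\vee}$ is an equivalence
$\cC^{\opp}\cong\cP(B^{\opp})$, and that
\[
\cC\otimes_{R}\cC^{\opp}\to\cP(B^{e}),\qquad(M,M')\mapsto M\otimes_{R}M'^{\vee}
\]
is fully faithful. Its image generates, because \eqref{eq:M} also holds in the
category of bimodules when $M$ is a bimodule. So it is an equivalence.
Finally
\[
\RHom_{B^{e}}(M\otimes_{R}M'^{\vee},\Delta)=\RHom_{B}(M,M'^{\vee\vee})
=\RHom_{B}(M,M').
\]
Thus the diagonal bimodule of $\cC$ is represented by the object $\Delta$ of
$\cC\otimes_{R}\cC^{\opp}$. This says that $\cC$ is smooth.
\end{pf}

\section{The main theorem}

\begin{thm}\label{thm:main}
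Let $n\geq2$. There are a smooth connected affine variety $S$ of dimension
$2n$, a point $0\in S$, a smooth and proper $S$-linear dg category $\cC$, and
a projective abelian scheme $A\to S$ of relative dimension $2n$, with the
following properties.
\begin{itemize}
\item[{\bf(a)}] We have $\cC_{0}\cong\Perf(E^{n})$. The Serre functor of $\cC$
  is $[n]$, and there is an equivalence
  $\cC\otimes_{S}\cC^{\opp}\cong\Perf(A)$ taking $\Delta$ to $\cO_{0}$. In
  particular every fiber $\cC_{s}$ is a non-commutative abelian variety of
  dimension $n$.
\item[{\bf(b)}] Each fiber $\cC_{s}$ is equivalent to at most countably many
  others.
\item[{\bf(c)}] Let $s\in S(\bC)$ be very general. Then the identity component
  of the group of autoequivalences of $\cC_{s}$ is isomorphic to $A_{s}$. This
  is a simple abelian variety, of Weil type, with
  $\op{End}(A_{s})\otimes\mathbb{Q}=\mathbb{Q}(\sqrt{-3})$.
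\item[{\bf(d)}] For such $s$ the category $\cC_{s}$ is not equivalent to
  $\Perf(Y,\alpha)$ for any smooth projective variety $Y$ and any
  $\alpha\in\op{Br}(Y)$. If $\cC_{s}\cong\cC'\otimes\cC''$ with $\cC'$ and $\cC''$
  smooth and proper, then $HH^{1}(\cC')=0$ or $HH^{1}(\cC'')=0$. In particular
  $\cC_{s}$ is not a tensor product of two non-commutative abelian varieties of
  positive dimension.
\end{itemize}
\end{thm}
\begin{pf}
{\bf Step 1.} We first work over $R$. Take $B$ from
Proposition~\ref{prop:formal}. The bimodules $\iota\rho^{\pm1}$ lift, by taking
completed tensor products of the lifts in part (c) of that proposition. By
Lemma~\ref{lem:ample} we can apply Theorem~\ref{thm:criterion}. We obtain
$\cC$ and $A$ over $R$.

The lift of $\rho$ is an autoequivalence of $\cC$, because its reduction is
one. Conjugation by it is an autoequivalence of $\Perf(A)$ which fixes
$\cO_{0}$. On the closed fiber it permutes the skyscraper sheaves, so there its
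kernel is a line bundle on the graph of an automorphism. A flat deformation
of such a kernel has the same form. We get an automorphism $r$ of the abelian
scheme $A$. It acts on $\op{Lie}(A_{0})=HH^{1}(X)$ with eigenvalues $\zeta$ and
$\zeta^{-1}$, each of multiplicity $n$. Hence $r^{2}+r+1=0$, and $A$ is of Weil
type for $\mathbb{Q}(r)=\mathbb{Q}(\sqrt{-3})$.

The Serre bimodule of $\cC$, shifted by $[-n]$, is a lift of $\cO_{0}$. So it is
the structure sheaf of a section $a$ of $A$ through the origin of $A_{0}$. The
Serre functor commutes with $\rho$, and so $a$ lies in the finite \'etale group
$\ker(1-r)$. Thus $a=0$, and the Serre functor is $[n]$.

Put $\partial_{p}=\partial(\sigma_{p})$ and $\epsilon_{p}=\epsilon(\sigma_{p})$. By
Lemma~\ref{lem:tangent}, the Kodaira--Spencer class of $A$ in the direction
$t_{pq}$ is
\begin{equation}\label{eq:ks}
\kappa_{pq}=\partial_{p}\otimes\epsilon_{q}-\partial_{q}\otimes\epsilon_{p}.
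\end{equation}

\medskip\noindent
{\bf Step 2.} We pass to an algebraic base. A smooth and proper dg algebra over
$R$ is defined over a finitely generated $\bC$-subalgebra $R_{1}\subset R$
\cite{Toen}. Perfect modules and morphisms between them are of finite
presentation. So after enlarging $R_{1}$ we may assume that $A$, its
polarization, the automorphism $r$, and the equivalence and isomorphisms in
(a) are all defined over $R_{1}$.

By Artin approximation \cite{Artin} there is a homomorphism from $R_{1}$ to the
ring of functions on an affine \'etale neighborhood $(S,0)$ of the origin in
$\mathbb{A}^{2n}$, which agrees with the inclusion $R_{1}\subset R$ modulo
$\fm^{2}$. Base change gives families $\cC$ and $A$ over $S$ which satisfy (a).
The Kodaira--Spencer classes of $A$ at $0$ are still given by \eqref{eq:ks}.

These classes are linearly independent. After shrinking $S$ we may assume
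that it is connected and that its map to the moduli space of polarized
abelian varieties has finite fibers. If $\cC_{s}\cong\cC_{s'}$, then $A_{s}$ and
$A_{s'}$ are derived equivalent. An abelian variety is derived equivalent to
only finitely many abelian varieties \cite{Orlov1}, and each has countably many
polarizations. This proves (b).

\medskip\noindent
{\bf Step 3.} We compute the endomorphisms of the geometric generic fiber of
$A$. All its torsion points are defined over the completed local ring
$\widehat{\cO}_{S,0}$. Hence its endomorphisms are defined over the fraction
field of this ring, and they extend over the ring because it is normal.

Let $f$ be such an endomorphism. Write $a$ and $b$ for its actions on
$H^{0}(T_{A_{0}})$ and on $H^{1}(\cO_{A_{0}})$. Since $f$ is defined over the first
order neighborhood of $0$, we have
$(a\otimes1)\kappa_{pq}=(1\otimes b)\kappa_{pq}$ for every edge. That is,
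\[
a\partial_{p}\otimes\epsilon_{q}-a\partial_{q}\otimes\epsilon_{p}
=\partial_{p}\otimes b\epsilon_{q}-\partial_{q}\otimes b\epsilon_{p}.
\]
It follows that $a$ preserves the span of $\partial_{p},\partial_{q}$ and that $b$
preserves the span of $\epsilon_{p},\epsilon_{q}$. Every vertex of $\Gamma$ has two
distinct neighbors, so $a$ and $b$ are diagonal. Their eigenvalues satisfy
$a_{p}=b_{q}$ whenever $p$ and $q$ are adjacent. As $\Gamma$ is a cycle, the pair
$(a,b)$ is determined by the values of $a$ at two adjacent vertices.

The complexified endomorphism algebra acts faithfully on $H^{1}(A_{0},\bC)$, and
this action is determined by $(a,b)$. So the algebra has dimension at most
two, and the rational endomorphism algebra equals $\mathbb{Q}(r)$. The same is
then true for $A_{s}$ with $s$ very general. Since $\mathbb{Q}(r)$ is a field,
$A_{s}$ is simple.

\medskip\noindent
{\bf Step 4.} The autoequivalences of a smooth and proper category form a group
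scheme, locally of finite type, with Lie algebra $HH^{1}$ \cite{TV1}. For
$\cC_{s}$ this group is open in the moduli space of simple objects of
$\cC_{s}\otimes\cC_{s}^{\opp}\cong\Perf(A_{s})$. The skyscraper sheaves form another
open subset, and both contain $\Delta$. So the identity component
$\op{Aut}^{0}(\cC_{s})$ is birational to $A_{s}$. It is therefore not uniruled, and
by Chevalley's theorem it is an abelian variety. Hence it is isomorphic to
$A_{s}$. This completes the proof of (c).

It follows that for very general $s$ every algebraic subgroup of
$\op{Aut}^{0}(\cC_{s})$ has dimension $0$ or $2n$. Suppose that
$\cC_{s}\cong\Perf(Y,\alpha)$. The Serre functor shows that $\dim Y=n$ and that
$K_{Y}$ is trivial. Hence $h^{0}(T_{Y})=h^{1}(\cO_{Y})\leq n$. On the other hand
\[
2n=\dim HH^{1}(\cC_{s})\leq h^{0}(T_{Y})+h^{1}(\cO_{Y}).
\]
So $\op{Pic}^{0}(Y)$ is a subgroup of dimension $n$, which is impossible.

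Suppose finally that $\cC_{s}\cong\cC'\otimes\cC''$. By the K\"unneth formula
$HH^{1}(\cC_{s})=HH^{1}(\cC')\oplus HH^{1}(\cC'')$. So the image of
$\op{Aut}^{0}(\cC')$ is a subgroup of dimension $\dim HH^{1}(\cC')$, and this
number is $0$ or $2n$. A non-commutative abelian variety of dimension $d$ has
$\dim HH^{1}=2d$, which gives the last assertion of (d).
\end{pf}

\begin{rem}\label{rem:scope}
The $\rho$-invariant part of $HH^{2}(E^{n})$ is spanned by all $n^{2}$ classes
$\sigma_{i}^{+}\sigma_{j}^{-}$. Under Lemma~\ref{lem:tangent} it corresponds to the
tangent space of the full moduli space of polarized abelian varieties of Weil
type. We do not know whether all these deformations are algebraic for general
$n$. Objects which deform in all these directions are what Markman's approach
\cite{Markman} to the Hodge conjecture for Weil classes calls for, and we claim
no new case of that conjecture. The Weil classes are known to be algebraic on
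Prym varieties of cyclic triple covers \cite{Schoen}, and the case of split
eightfolds has been announced in \cite{OpenAI}. It would be interesting to know
whether the $A_{s}$ are isogenous to such Prym varieties.
\end{rem}

\appendix

\section{Deformations of dg categories}\label{app:def}

We recall the standard formalism; see \cite{Keller,Lowen,LV,Manetti}. For a
small dg category $\cA$ the complex $C^{*}(\cA)[1]$ is a dg Lie algebra. Its
Maurer--Cartan elements over $R$ are the curved $A_{\infty}$-deformations of
$\cA$. The curvature is the component with no arguments.
\begin{itemize}
\item[(D1)] Restriction to a full subcategory which generates $\cA$ is a
  quasi-isomorphism of dg Lie algebras. So it is bijective on gauge classes of
  Maurer--Cartan elements.
\item[(D2)] Let $(m_{j})_{j\geq0}$ be a deformation. A {\em lift} of an object
  $M$ is an element $b\in\cA^{1}(M,M)\,\widehat{\otimes}\,\fm$ with
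  $\sum_{j}m_{j}(b,\dots,b)=0$. The lifts form an uncurved $A_{\infty}$-category,
  which up to equivalence depends only on the gauge class. The curvature at
  any set of objects which have lifts can be removed by a gauge
  transformation.
\item[(D3)] Suppose that a generator $U$ has a lift with endomorphism algebra
  $B$. Then $\op{Hom}(U,-)$ sends lifts fully faithfully to $B$-modules. An
  object $M$ has a lift if and only if the $B_{0}$-module $\op{Hom}(U,M)$ does.
  Indeed, the two lifting problems are compared by the quasi-isomorphism
  $\cA(M,M)\to\REnd_{B_{0}}(\op{Hom}(U,M))$.
\end{itemize}
A dg Lie algebra is {\em unobstructed} if its Maurer--Cartan elements lift along
every surjection of local Artin algebras.

\begin{lem}\label{lem:dgla}
Let $f:\mathfrak{a}\to\mathfrak{b}$ be a morphism of dg Lie algebras.
\begin{itemize}
\item[{\bf(a)}] If $\mathfrak{b}$ is unobstructed and $H^{2}(f)$ is injective, then
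  $\mathfrak{a}$ is unobstructed.
\item[{\bf(b)}] If $\mathfrak{a}$ is unobstructed and $H^{1}(f)$ is surjective, then
  every Maurer--Cartan element of $\mathfrak{b}$, over $R$ or over an Artin algebra,
  is gauge equivalent to one from $\mathfrak{a}$. In particular $\mathfrak{b}$ is
  unobstructed.
\end{itemize}
\end{lem}
\begin{pf}
The obstruction to lifting along a small extension lies in $H^{2}$ and is
functorial. This gives (a). For (b) use induction on small extensions. Lift the
element of $\mathfrak{a}$ and the gauge transformation arbitrarily. The
discrepancy is a cocycle of degree one in $\mathfrak{b}$. Write it as the image of
a cocycle of $\mathfrak{a}$ plus a coboundary, and correct the two lifts
accordingly.
\end{pf}

\begin{lem}\label{lem:inversion}
Let $X$ be an abelian variety. The Hochschild dg Lie algebra of $\Perf(X)$ is
unobstructed. If $B$ is perfect over $R$ and $\Perf(B_{0})\cong\Perf(X)$, then the
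bimodule $\iota$ lifts to $\cP(B^{e})$.
\end{lem}
\begin{pf}
By (D1) we may use a model of $\Perf(X)$ on which $\iota$ acts strictly. Let
$\mathfrak{g}$ be its Hochschild dg Lie algebra. The inversion acts on $HH^{k}(X)$
by $(-1)^{k}$. Hence $H^{2}(\mathfrak{g}^{\iota})=0$ and
$H^{1}(\mathfrak{g}^{\iota})=H^{1}(\mathfrak{g})$. By Lemma~\ref{lem:dgla}(b), the
algebra $\mathfrak{g}$ is unobstructed, and $B$ is the endomorphism algebra of a
lift $U$ of a generator in an $\iota$-invariant deformation. Then
$\op{Hom}(U,\iota U)$ is the required bimodule.
\end{pf}

\section{Modules over a formal deformation}

Let $B$ be a dg $R$-algebra which is perfect over $R$, and assume that $B_{0}$ is
smooth. Recall that over a smooth algebra every module which is perfect over
the base ring is perfect. By Nakayama's lemma, a morphism in $\cP(B)$ is an
isomorphism if its reduction is one.

\begin{lem}\label{lem:nak}
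For $M,M'\in\cP(B)$ the complex $\RHom_{B}(M,M')$ is perfect over $R$, and its
reduction is $\RHom_{B_{0}}(M_{0},M'_{0})$. The analogous statement holds for
completed tensor products over $B$.
\end{lem}
\begin{pf}
The complex is derived $\fm$-complete, because $M'$ is. Its reduction is as
stated, because $\bC$ is a perfect $R$-module. The $B_{0}$-module $M_{0}$ is
perfect, so the reduction has finite dimensional total cohomology. A derived
complete complex with this property is perfect over $R$. The same argument
applies to completed tensor products.
\end{pf}

\begin{lem}\label{lem:gen}
Let $T\in\cP(B)$. If $T_{0}$ generates $\Perf(B_{0})$ and $\Lambda=\REnd_{B}(T)$ is
smooth over $R$, then $\cP(B)=\langle T\rangle\cong\Perf(\Lambda)$.
\end{lem}
\begin{pf}
Let $M\in\cP(B)$. The $\Lambda$-module $\RHom_{B}(T,M)$ is perfect over $R$ by
Lemma~\ref{lem:nak}, and hence is perfect. So the source of the evaluation map
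\[
\RHom_{B}(T,M)\otimes_{\Lambda}T\to M
\]
lies in $\langle T\rangle$. The reduction of this map is an isomorphism because
$T_{0}$ generates. Therefore the map is an isomorphism.
\end{pf}

\end{document}
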